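# The two-phase Alt–Phillips problem in all dimensions: free boundary regularity and the threshold γ = 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sign-changing minimizers of $\int\frac12|\nabla u|^2+\lambda_+(u^+)^\gamma+\lambda_-(u^-)^\gamma$ for $0<\gamma<1$. Regularity of their free boundaries was known only in the plane. We prove that in $\mathbb R^n$ both free boundaries are $C^1$ hypersurfaces outside a closed set of dimension at most $n-3$, a bound attained for $\gamma$ near $1$. The regular part is $C^{1,\alpha}$ if $\gamma<2/3$. For every $\gamma\ge 2/3$ it is $C^{1,\log}$ and can fail to be $C^{1,\alpha}$ for all $\alpha>0$. The proof uses the two-stage directional monotonicity method of Shahgholian, Uraltseva and Weiss, with stability in place of the maximum principle.

## 1. Introduction

Fix $n\ge2$, $\gamma\in(0,1)$ and $\lambda_\pm>0$, and let
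$$J(u;D)=\int_D\tfrac12|\nabla u|^2+W(u),\qquad W(s)=\lambda_+(s^+)^\gamma+\lambda_-(s^-)^\gamma .$$
A *minimizer* in an open set $D\subset\mathbb R^n$ is a function in $H^1_{\rm loc}(D)$ that minimizes $J$ under compactly supported perturbations. Put
$$\Omega^\pm=\{\pm u>0\},\qquad \Gamma^\pm=D\cap\partial\Omega^\pm,\qquad \Gamma=\Gamma^+\cup\Gamma^- .$$
The main difficulty lies at the *branch points*, the points of $\Gamma^+\cap\Gamma^-$ where $\nabla u=0$.

### Previous results

Nonnegative minimizers were treated by Alt and Phillips [AP]. For sign-changing minimizers, regularity near branch points in all dimensions is known at both ends of our range of exponents. Shahgholian, Uraltseva and Weiss [SUW1] proved $C^1$ regularity for $\gamma=1$. De Philippis, Spolaor and Velichkov [DSV] proved $C^{1,\alpha}$ regularity for $\gamma=0$. The convex range $1<\gamma<2$ is studied in [FS].

For $0<\gamma<1$ the functional is not convex and its Euler–Lagrange equation is singular. Lindgren and Petrosyan [LP] proved in 2008 that $\Gamma^\pm$ are $C^1$ when $n=2$. For $n\ge3$, the best result I know is the 2026 estimate of Alamri and Urbano [AU]: the set $\Gamma\cap\{\nabla u=0\}$ has locally finite Hausdorff measure in dimension $n-1+\frac{\gamma}{2-\gamma}$.

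### New results

Constants are *universal* if they depend only on $n,\gamma,\lambda_\pm$. Let $\beta=2/(2-\gamma)\in(1,2)$. The rescalings $u_{x,r}(y)=r^{-\beta}u(x+ry)$ preserve minimality, and their subsequential limits as $r\to0$ are called *blow-ups*. Put
$$h(s)=c_+(s^+)^\beta-c_-(s^-)^\beta,\qquad c_\pm=(2\lambda_\pm/\beta^2)^{\beta/2}.$$
The functions $H(x\cdot\nu)$ with $|\nu|=1$ and $H\in\{h,h^+,-h^-\}$ are called *flat*. A point $x\in\Gamma$ is *regular* if $\nabla u(x)\ne0$ or if some blow-up at $x$ is flat. The other points of $\Gamma$ form the singular set $\Sigma$.

For a small universal $\alpha>0$ and $0<r\le 1/2$, set
$$\mu(r)=r^\alpha\quad\text{if }\gamma<\tfrac23,\qquad\qquad \mu(r)=|\log r|^{-\alpha}\quad\text{if }\gamma\ge\tfrac23 .$$
Write $x=(x',x_n)$ and $Z=B'_{1/10}\times(-\frac1{10},\frac1{10})$, where $B'_r\subset\mathbb R^{n-1}$.

**Theorem 1 (flatness implies regularity).** There are universal $\varepsilon_0,\alpha,C>0$ with the following property. Let $u$ be a minimizer in $B_1$ with $\|u-h(x_n)\|_{L^\infty(B_1)}\le\varepsilon_0$. Then there are $C^1$ functions $g^-\le g^+$ on $B'_{1/10}$ such that
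$$\Omega^\pm\cap Z=\{x\in Z:\pm(x_n-g^\pm(x'))>0\},\qquad |\nabla g^\pm(x')-\nabla g^\pm(y')|\le C\mu(|x'-y'|).$$
Every point of $\Gamma\cap Z$ is regular. The same holds with $h^+$ or $-h^-$ in place of $h$, the other phase then being absent from $Z$.

**Theorem 2 (partial regularity).** For every minimizer, $\Sigma$ is relatively closed and has Hausdorff dimension at most $n-3$. It is empty if $n=2$ and locally finite if $n=3$. The sets $\Gamma^\pm\setminus\Sigma$ are $C^1$ hypersurfaces whose normals locally have modulus of continuity $C\mu$.

**Theorem 3 (the threshold is sharp).** Let $n\ge2$, $\frac23\le\gamma<1$ and $\lambda_+=\lambda_-$. There is a minimizer with a regular branch point near which $\Gamma^+$ is not $C^{1,\tau}$ for any $\tau>0$.

The bound $n-3$ is attained. Savin and Yu [SY] proved that the radial cone $c|x|^\beta$ is a minimizer in $\mathbb R^3$ for $\gamma$ near $1$, and its trivial extension has $\Sigma=\{0\}\times\mathbb R^{n-3}$. To my knowledge, the moduli $\mu$ and Theorem 3 are new even in the plane. I do not decide whether $\Sigma$ can contain two-phase points when $n\ge3$.

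### Method

In [SUW1, SUW2], closeness to $h$ is upgraded to an exact inequality $\partial_eu\ge\kappa|u|$ by the maximum principle. In the one-phase obstacle problem this device goes back to Caffarelli [C]. The parabolic paper [SUW2] applies it twice, the first application supplying what the second needs.

For $\gamma<1$ the linearized operator $\Delta-W''(u)$ has an unbounded potential of the wrong sign, so that argument fails. However, $\kappa|u|-\partial_eu$ is still a strict subsolution, and we insert its positive part into the second variation.

The first stage gives a cone of monotonicity. The second stage uses this cone to prove a Harnack inequality for $\partial_eu/\partial_nu$ up to the free boundary. Its barrier is an infinitesimal conformal map. Kelvin transforms were used for a related purpose in one-phase problems by Allen, Kriventsov and Shahgholian [AKS].

The threshold comes from the weight $\operatorname{dist}(\cdot,\Gamma)^a$, where
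$$a=2(\beta-1)=\frac{2\gamma}{2-\gamma}.$$
Functions with finite energy for this weight have traces exactly when $a<1$, that is, when $\gamma<2/3$.

## 2. Preliminaries

Write $f=W'$ on $\mathbb R\setminus\{0\}$, and $u_e=e\cdot\nabla u$ for any $e\in\mathbb R^n$. We use the following known facts.

**(P1) Optimal regularity** [GG]. If $\bar u$ is the harmonic replacement of a minimizer $u$ in $B_r$, then
$$r^{-n}\int_{B_r}|\nabla(u-\bar u)|^2\le Cr^{2(\beta-1)}.\tag{2.1}$$
This follows from $\int|\nabla(u-\bar u)|^2\le C\int|u-\bar u|^\gamma$ and Poincaré's inequality. Campanato's iteration then gives
$$\|u\|_{C^{1,\beta-1}(B_{1/2})}\le C\big(1+\|u\|_{L^\infty(B_1)}\big).$$
The argument applies to any potential $F(x,s)$ that is uniformly $\gamma$-Hölder in $s$ for $|s|\le\|u\|_\infty$.

**(P2) Nondegeneracy.** In $\{u\neq0\}$, $u$ is smooth and $\Delta u=f(u)$. Hence $u^\pm$ are subharmonic. Moreover,
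$$\sup_{B_r(x)}u^\pm\ge cr^\beta\qquad\text{if }x\in\overline{\Omega^\pm}\text{ and }B_r(x)\Subset D .$$
For $x\in\Omega^+$, this follows from the maximum principle for $u(y)-\gamma\lambda_+M^{\gamma-1}|y-x|^2/(2n)$ in $\Omega^+\cap B_r(x)$, where $M=\sup_{B_r(x)}u$.

**(P3) Compactness and blow-ups** [W, LP]. Locally bounded sequences of minimizers subconverge in $C^1_{\rm loc}$ to minimizers. At points of $\Gamma\cap\{\nabla u=0\}$, blow-ups exist and are nonzero $\beta$-homogeneous minimizers.

**(P4) Planar one-phase cones** [AP]. A nonzero $\beta$-homogeneous minimizer in $\mathbb R^2$ that does not change sign is flat.

We also use repeatedly that $\nabla u=0$ a.e. on $\{u=0\}$.

## 3. Two stability inequalities

For $e\in\mathbb R^n$ and $t\in\mathbb R$, define
$$Xv=v_e+t\big(|x|^2v_n-2x_n\,x\cdot\nabla v-(n-2)x_nv\big).$$
A direct computation gives
$$\Delta Xv=X\Delta v-4tx_n\Delta v.\tag{3.1}$$

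**Lemma 3.1.** Let $u$ be a minimizer in a ball $B$, and let $\eta$ be Lipschitz with compact support in $B$.

(a) Let $\kappa>0$ satisfy $\kappa\ge4n|tx_n|$ on $\operatorname{supp}\eta$, and put $z=(\kappa|u|-Xu)^+$. Then
$$\frac\kappa2\int_{\{u\ne0\}}|f(u)|\,z\,\eta^2\le\int z^2|\nabla\eta|^2 .$$

(b) For $e,e'\in\mathbb R^n$ and $U=(u_e,u_{e'})$,
$$\int_{\{u\ne0,\ U\ne0\}}\frac{|u_e\nabla u_{e'}-u_{e'}\nabla u_e|^2}{|U|^2}\,\eta^2\le\int|U|^2|\nabla\eta|^2 .$$

Part (a) is the main tool: its left side is linear in $z$, while its right side is quadratic. Part (b) is a version of the Sternberg–Zumbrun inequality [SZ].

**Proof.** *Step 1: approximation.* Shrinking $B$, we may assume $u\in C^{1,\beta-1}(\overline B)$. Choose $f_1\in C^\infty(\mathbb R)$ with $f_1=f$ for $|s|\ge1$, $sf_1(s)>0$ for $s\neq0$, and $f_1'(0)>0$. Put
$$f_\varepsilon(s)=\varepsilon^{\gamma-1}f_1(s/\varepsilon),\qquad W_\varepsilon(s)=\int_0^sf_\varepsilon .$$
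The functions $W_\varepsilon$ are uniformly $\gamma$-Hölder, and
$$|W_\varepsilon-W|\le C\varepsilon^\gamma,\qquad |f_\varepsilon|\le C\varepsilon^{\gamma-1},\qquad |sf_\varepsilon'(s)|\le C|f_\varepsilon(s)|.$$

Let $v=v^\varepsilon$ minimize
$$\int_B\tfrac12|\nabla v|^2+W_\varepsilon(v)+\tfrac14(v-u)^4$$
with $v=u$ on $\partial B$. Truncation gives $|v|\le\sup_B|u|$. Comparing with $u$, and then using the minimality of $u$, gives $\int_B(v-u)^4\le C\varepsilon^\gamma$.

By (P1), $v\to u$ in $C^1_{\rm loc}(B)$. We have
$$\Delta v=f_\varepsilon(v)+(v-u)^3,\tag{3.2}$$
and the last term tends to zero in $C^1_{\rm loc}(B)$. By Schauder estimates, $v\in C^3(B)$ and $v\to u$ in $C^2_{\rm loc}(\{u\ne0\})$.

Set $V=f_\varepsilon'(v)+3(v-u)^2$ and $L=\Delta-V$. The second variation
$$Q(\zeta)=\int|\nabla\zeta|^2+V\zeta^2$$
is nonnegative on $H_0^1(B)$. For locally Lipschitz $y$, expanding $Q(y^+\eta)\ge0$ gives
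$$\langle Ly,\,y^+\eta^2\rangle\le\int(y^+)^2|\nabla\eta|^2.\tag{3.3}$$

*Step 2: proof of (a).* Below, $o(1)$ denotes terms tending to zero locally uniformly as $\varepsilon\to0$. By (3.1), (3.2) and Kato's inequality,
$$LXv=tx_n\big((n-2)vf_\varepsilon'(v)-(n+2)f_\varepsilon(v)\big)+o(1),$$
$$L|v|\ge\operatorname{sgn}(v)\big(f_\varepsilon(v)-vf_\varepsilon'(v)\big)+o(1).$$
Where $|v|\ge\varepsilon$ we have $vf_\varepsilon'(v)=(\gamma-1)f(v)$. Therefore $y=\kappa|v|-Xv$ satisfies, as a measure on $\operatorname{supp}\eta$,
$$Ly\ge\frac\kappa2|f(v)|\mathbf 1_{\{|v|\ge\varepsilon\}}-C|f_\varepsilon(v)|\mathbf 1_{\{|v|<\varepsilon\}}+o(1).$$
Constants in this step are independent of $\varepsilon$. Now $y^+\to z$ locally uniformly, and $y^+\le C(|v|+|\nabla v|)$. By (3.3) and Fatou's lemma, it remains to show that
$$\int_{\{|v|<\varepsilon\}}|f_\varepsilon(v)|\,(\varepsilon+|\nabla v|)\,\eta^2\to0.\tag{3.4}$$

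Let $\zeta\ge0$ be a cutoff equal to $1$ on $\operatorname{supp}\eta$, and let $T_\tau(s)=\max(-1,\min(1,s/\tau))$. Testing (3.2) with $\zeta T_\tau(v)$ gives
$$\frac1\tau\int_{\{|v|<\tau\}}|\nabla v|^2\zeta+\int f_\varepsilon(v)T_\tau(v)\zeta\le C .$$
Both terms are nonnegative. Letting $\tau\to0$, and separately taking $\tau=\varepsilon$, we obtain
$$\int|f_\varepsilon(v)|\zeta\le C,\qquad \int_{\{|v|<\varepsilon\}}|\nabla v|^2\zeta\le C\varepsilon .$$
The first bound gives $\int f_\varepsilon(v)^2\zeta\le C\varepsilon^{\gamma-1}$. By Cauchy–Schwarz, the integral in (3.4) is at most $C\varepsilon+C\varepsilon^{\gamma/2}$.

*Step 3: proof of (b).* Let $U^\varepsilon=(v_e,v_{e'})$. Since $LU^\varepsilon=o(1)$,
$$Q(\eta v_e)+Q(\eta v_{e'})=\int|U^\varepsilon|^2|\nabla\eta|^2+o(1).$$
Subtracting $Q(\eta|U^\varepsilon|)\ge0$ yields
$$\int\big(|\nabla U^\varepsilon|^2-|\nabla|U^\varepsilon||^2\big)\eta^2\le\int|U^\varepsilon|^2|\nabla\eta|^2+o(1).$$
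The expression in parentheses is nonnegative. It equals $|v_e\nabla v_{e'}-v_{e'}\nabla v_e|^2/|U^\varepsilon|^2$ where $U^\varepsilon\ne0$. Fatou's lemma finishes the proof. ∎

## 4. Directional monotonicity in two stages

Call $u$ *$\theta$-monotone* in a ball if $|\nabla'u|\le\theta u_n$ there, where $\nabla'$ is the gradient in $x'$.

### First stage

**Proposition 4.1.** For each $\theta\in(0,1)$ there is $\varepsilon>0$, depending only on $\theta,n,\gamma,\lambda_\pm$, with the following property. If $u$ is a minimizer in $B_1$ and $\|u-H(x_n)\|_{L^\infty(B_1)}\le\varepsilon$ for some $H\in\{h,h^+,-h^-\}$, then $u$ is $\theta$-monotone in $B_{1/4}$.

**Proof.** Let $e=\theta e_n+e'$, where $e'\perp e_n$ and $|e'|=1$. Put $z=(\theta|u|-u_e)^+$. By (P1), $z$ is universally bounded in $C^{0,\beta-1}(B_{1/2})$. Since $H'\ge|H|$ on $[-1,1]$, interpolation shows that $\sup_{B_{1/2}}z\to0$ as $\varepsilon\to0$, uniformly in $u$ and $e'$.

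We have $|f(u)|\ge c$ on $\{u\ne0\}$, and $z=0$ a.e. on $\{u=0\}$. Lemma 3.1(a) with $t=0$ and $\kappa=\theta$ therefore gives
$$c\theta\int z\eta^2\le\int z^2|\nabla\eta|^2 .$$
Let $r_k=\frac14+2^{-k-2}$ and $I_k=\int_{B_{r_k}}z$. The Hölder bound implies $\sup_{B_{r_k}}z\le CI_k^{s}$ with $s=\frac{\beta-1}{n+\beta-1}$. Taking cutoffs between $B_{r_{k+1}}$ and $B_{r_k}$, we get
$$I_{k+1}\le C\theta^{-1}4^kI_k^{1+s}.$$
If $\varepsilon$ is small, then $I_0$ is small and $I_k\to0$. Thus $z=0$ in $B_{1/4}$. In particular $\theta u_n+u_{e'}\ge0$ there for every $e'$. ∎

### Consequences of monotonicity

Suppose a minimizer $u$ is $\theta$-monotone in a ball. Within that ball, $u(y)\ge u(x)$ whenever $y_n-x_n\ge\theta|y'-x'|$. Each nonempty phase therefore has the form
$$\Omega^\pm=\{\pm(x_n-g^\pm(x'))>0\}$$
with $g^\pm$ a $\theta$-Lipschitz function. On $\Omega^\pm$ we put $d(x)=|x_n-g^\pm(x')|$.

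In $\{u\neq0\}$, every $u_e$ solves
$$\Delta v=f'(u)v.\tag{4.1}$$
Moreover $u_n>0$ there. Otherwise the strong maximum principle would give $u_n=0$, hence $\nabla u=0$, on an open subset of $\{u\ne0\}$. This contradicts $\Delta u=f(u)\neq0$.

Let $p^\pm=\pm e_n/2$.

**Lemma 4.2.** Let $u$ be a $\frac1{10}$-monotone minimizer in $B_{10}$ with $0\in\Gamma^+$. With universal $c,C,N,\sigma>0$, the following hold in $\Omega^+\cap B_1$.

1. $c\,d^N v(p^+)\le v\le C d^{-N}v(p^+)$, both for $v=u$ and for every nonnegative solution $v$ of (4.1) in $\Omega^+\cap B_{10}$.
2. $u\le Cd^\sigma u(p^+)$. Also $\sup_{B_2}u^+\le Cu(p^+)$.
3. $c\,d^\beta\le u\le Cd\,u_n$.

The analogous statements hold for the negative phase.

**Proof.** For $x\in\Omega^+\cap B_5$, let $\bar x=(x',g^+(x'))$ and $d=d(x)$. Monotonicity and (P2) give
$$u(x)\ge\sup_{B_{d/2}(\bar x)}u^+\ge cd^\beta.\tag{4.2}$$
Hence $|f'(u)|+|f(u)/u|\le Cd^{-2}$. Harnack's inequality therefore holds, with a universal constant, for $u$ and for nonnegative solutions of (4.1) on balls of radius $cd$. A Harnack chain proves item 1 in all of $\Omega^+\cap B_4$. In particular, $\sup_{B_2}u^+\le u(3e_n)\le Cu(p^+)$.

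Now let $x\in\Omega^+\cap B_1$. The subharmonic function $u^+$ vanishes on a fixed fraction of each ball $B_r(\bar x)$ with $r\le1$. Iterating the mean value inequality gives
$$\sup_{B_{\tau r}(\bar x)}u^+\le C\tau^\sigma\sup_{B_r(\bar x)}u^+\qquad(0<\tau<1).$$
With $r=1/2$ this proves item 2. With $r=d/2$ and (4.2), it gives $u(\bar x+\tau_0de_n)\le u(x)/2$ for a universal $\tau_0>0$. So $u_n\ge u(x)/(2d)$ somewhere on the segment from $\bar x+\tau_0de_n$ to $x$. Harnack's inequality for $u_n$ proves item 3. ∎

### Second stage

**Proposition 4.3.** There are universal $\delta\in(0,\frac1{10}]$ and $c>0$ with the following property. Let $u$ be a $\delta$-monotone minimizer in $B_{10}$, let $e\in\mathbb R^n$, and put $\psi=u_e/u_n$.

(a) If $0\in\Gamma^+\cap\Gamma^-$ and $\psi\ge0$ in $\{u\ne0\}$, then
$$\psi\ge c\min\{\psi(p^+),\psi(p^-)\}\quad\text{in }B_\delta\cap\{u\neq0\}.$$

(b) If $0\in\Gamma^+$, $\Gamma^+\cap\Gamma^-\cap B_1=\emptyset$ and $\psi\ge0$ in $\Omega^+$, then $\psi\ge c\,\psi(p^+)$ in $B_\delta\cap\Omega^+$.

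**Proof.** (a) Let
$$S=\{|x'|<\tfrac12,\ |x_n|<\delta\},\qquad S_0=\{|x'|^2\le\tfrac3{16},\ |x_n|\le\tfrac34\delta\}.$$
For $|x'|\le\frac12$ we have $|g^\pm|\le\delta/2$. By Lemma 4.2(1), applied to $u_e$ and $u_n$,
$$\psi\ge t:=c(\delta)\min_\pm\psi(p^\pm)\quad\text{in }S\cap\{|x_n|>\tfrac34\delta\}.$$
We may assume $t>0$. Define $X$ with this $t$ and with the vector $e-\frac t8e_n$. Take $\kappa=4nt\delta$. In $S\cap\{u\ne0\}$,
$$Xu-\kappa|u|=u_n\Big[\psi+t\big(|x'|^2-\tfrac18+E\big)\Big],\qquad|E|\le C\delta.\tag{4.3}$$
Here we used $|\nabla u|\le2u_n$ and $|u|\le Cu_n$, so $C$ is independent of $\delta$. Fix $\delta$ with $C\delta\le\frac1{32}$.

The bracket in (4.3) is positive outside $S_0$, since there either $|x'|^2>\frac3{16}$ or $\psi\ge t$. Hence $z=(\kappa|u|-Xu)^+$ vanishes a.e. in $S\setminus S_0$.

Choose $\eta\in C_c^\infty(S)$ equal to $1$ on $S_0$. The right side of Lemma 3.1(a) is zero, so $z=0$ throughout $S\cap\{u\neq0\}$. By (4.3), $\psi\ge t/16$ in $B_\delta\cap\{u\ne0\}$.

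(b) Argue in the same way in $\Omega^+$ alone, with $t=c(\delta)\psi(p^+)$. The compact sets $\overline{\Omega^+}\cap\overline S$ and $\overline{\Omega^-}\cap\overline S$ are disjoint. Multiply $\eta$ by a smooth function equal to $1$ near the first and to $0$ near the second. The right side of Lemma 3.1(a) is again zero. ∎

## 5. Proof of Theorem 1

For a $\delta$-monotone minimizer, let $\psi_i=u_i/u_n$ for $i<n$, so that $|\psi_i|\le\delta$. Define
$$\omega(x,r)=\max_{i<n}\ \operatorname*{osc}_{B_r(x)\cap\{u\neq0\}}\psi_i .$$

**Proposition 5.1.** Let $u$ be a $\delta$-monotone minimizer in $B_{10}$ with $0\in\Gamma^+\cap\Gamma^-$, and let $\omega=\omega(0,10)$. There are universal $c,K>0$ such that
$$\omega(0,\delta)\le(1-c\,\omega^K)\,\omega .$$
If $\gamma<2/3$, then $\omega(0,\delta)\le(1-c)\omega$.

**Proof.** Suppose that $\omega>0$ and that some $\psi=\psi_i$ has oscillation greater than $(1-\varepsilon)\omega$ in $B_\delta\cap\{u\ne0\}$. We reach a contradiction for $\varepsilon=c\,\omega^K$, and for a small universal $\varepsilon$ when $\gamma<2/3$. The idea is that the two free boundaries would have different slopes, and so would cross.

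*Step 1: each phase has almost constant slope.* Let $m$ and $M$ be the infimum and supremum of $\psi$ in $B_{10}\cap\{u\neq0\}$. Then $\omega/2\le M-m\le\omega$.

Both $\psi-m$ and $M-\psi$ are nonnegative and of the form $u_e/u_n$. Both have infimum at most $\varepsilon\omega$ in $B_\delta\cap\{u\ne0\}$. By Proposition 4.3(a), each is at most $C\varepsilon\omega$ at one of the points $p^\pm$. For small $\varepsilon$ these must be different points.

By Lemma 4.2(1), we can therefore label $\{k^+,k^-\}=\{m,M\}$ so that
$$|\psi-k^\pm|\le C\varepsilon\omega\,d^{-2N}\quad\text{in }\Omega^\pm\cap B_1.\tag{5.1}$$
After reflecting $x_i$ if necessary, $k^+-k^-\ge\omega/2$.

The gap $G=g^+-g^-$ satisfies $G\ge0$ and $G(0)=0$. For small $\ell>0$, the level set $\{u=\ell u(p^\pm)\}$ is a smooth graph $x_n=y_\ell^\pm(x')$ over $B'_{1/2}$. Implicit differentiation and Lemma 4.2 give
$$\partial_jy^\pm_\ell=-\psi_j(x',y_\ell^\pm),\qquad c\,\ell^{1/\sigma}\le|y_\ell^\pm-g^\pm|\le C\ell^{1/N}.\tag{5.2}$$
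Letting $\ell\to0$ shows that $G$ is $C\omega$-Lipschitz in $B'_{1/2}$.

*Step 2: arbitrary $\gamma$.* Take $\ell=(c_1\omega)^N$, with a universal $c_1$ so small that $|y_\ell^\pm-g^\pm|\le\omega/100$. Let $K=2N^2/\sigma$. If $\varepsilon=c\,\omega^K$ with $c$ small, then (5.1) and (5.2) give
$$|\partial_iy^\pm_\ell+k^\pm|\le C\varepsilon\omega^{1-K}\le\omega/100 .$$
Integrating from $0$ to $e_i/4$, we obtain the contradiction
$$G(e_i/4)\le-\frac\omega8+\frac{\omega}{200}+\frac{4\omega}{100}<0 .$$

*Step 3: a weighted energy bound.* Let $A=\sup_{B_2}|u|$. By (P2) and (P1), $A\ge c$ and $|\nabla u|\le CA$ in $B_1$. We claim that
$$u_n\ge cA\,d^{\beta-1}\quad\text{in }B_{3/4}\cap\{u\ne0\}.\tag{5.3}$$

Consider any sequence of minimizers as in the proposition with $A\to\infty$. By (P1) and (2.1), $u/A$ subconverges in $C^1_{\rm loc}(B_2)$ to a harmonic function $w$ with $w(0)=0$ and $w_n\ge0$. By Lemma 4.2(2), $\max_\pm|w(p^\pm)|\ge c$. Thus $w_n\not\equiv0$, and so $w_n>0$ in $B_2$.

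It follows that $u_n\ge cA$ in $B_{3/4}$ whenever $A$ exceeds a universal $A_0$. For $A\le A_0$, (5.3) follows from Lemma 4.2(3). This proves the claim.

Apply Lemma 3.1(b) with $e=e_i-me_n$ and $e'=\omega e_n$. Since $0\le\psi-m\le\omega$, it gives
$$\frac12\int_{\{u\ne0\}}u_n^2|\nabla\psi|^2\eta^2\le2\omega^2\int u_n^2|\nabla\eta|^2 .$$
With a cutoff between $B_{3/4}$ and $B_1$, (5.3) yields
$$\int_{B_{3/4}\cap\{u\neq0\}}d^{\,a}|\nabla\psi|^2\le C\omega^2.\tag{5.4}$$

*Step 4: $\gamma<2/3$.* Now $a<1$. Fix $s\in(0,\frac14)$. On each vertical line over $B'_{1/2}$, compare the value of $\psi$ on the graph of $y^\pm_\ell$ with its value at $d=s$. For small $\ell$, Cauchy–Schwarz bounds the square of the difference by
$$\int_0^s\tau^{-a}\,d\tau\int_0^s\tau^a|\nabla\psi(x',g^\pm\pm\tau)|^2\,d\tau .$$
Use (5.4), use (5.1) at $d=s$, and let $\ell\to0$. This gives
$$\|\partial_iG+k^+-k^-\|_{L^1(B'_{1/2})}\le b\,\omega,\qquad b=C\big(s^{(1-a)/2}+\varepsilon s^{-2N}\big).$$

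For $\rho<\frac14$, average the identity
$$G(x'+e_i/4)=G(x')+\int_0^{1/4}\partial_iG(x'+\tau e_i)\,d\tau$$
over $x'\in B'_\rho$. Since $G\ge0$, and $G\le C\rho\,\omega$ on $B'_\rho$, we find
$$0\le\big(C\rho-\tfrac18+C\rho^{1-n}b\big)\omega .$$
Choosing $\rho$, then $s$, then $\varepsilon$ universally small gives a contradiction. ∎

**Proof of Theorem 1.** By Proposition 4.1, $u$ is $\delta$-monotone in $B_{1/4}$ if $\varepsilon_0$ is small. The closeness assumption and (P2) give $\Gamma\cap B_{1/2}\subset\{|x_n|<\frac1{20}\}$. They also show that a phase absent from the model is absent from $B_{1/2}$. This gives the graph representation with Lipschitz $g^\pm$, and $\Gamma\cap Z\subset B_{1/8}$.

Let $x_0\in\Gamma^+\cap\Gamma^-\cap B_{1/5}$ and $\omega_j=\omega(x_0,(\delta/10)^j/20)$. Proposition 5.1, rescaled, gives $\omega_{j+1}\le(1-c\,\omega_j^K)\omega_j$. Hence $\omega_j\le Cj^{-1/K}$. For $\gamma<2/3$ the decay is geometric. In both cases, for small $\alpha$,
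$$\omega(x_0,r)\le C\mu(r)\qquad(r\le\tfrac1{20}).\tag{5.5}$$

Now let $x\in\Gamma^+\cap B_{1/8}$. Define $\omega^+(r)$ like $\omega(x,r)$, but using only $B_r(x)\cap\Omega^+$. Put
$$\rho=\min\{\tfrac1{40},\operatorname{dist}(x,\Gamma^+\cap\Gamma^-)\}.$$
For $\rho\le r\le\frac1{40}$ we have $\omega^+(r)\le C\mu(r)$. This is trivial if $\rho=\frac1{40}$. Otherwise it follows from (5.5) at a nearest two-phase point.

For $r\le\rho$, apply Proposition 4.3(b) to $u_{x,r/10}$ and the functions $\psi_i-\inf\psi_i$ and $\sup\psi_i-\psi_i$. This gives $\omega^+(\delta r/10)\le(1-c)\omega^+(r)$. So there is a universal $\alpha_1>0$ such that, taking $\alpha\le\alpha_1$,
$$\omega^+(r)\le C(r/\rho)^{\alpha_1}\mu(\rho)\le C\mu(r)\qquad(r\le\rho).$$

Over $B'_{r/2}(x')$, the level graphs $\{u=\ell\}$ converge uniformly to $g^+$ as $\ell\downarrow0$. Their slopes are $-\psi_i$. Hence the essential oscillation of $\nabla g^+$ on $B'_{r/2}(x')$ is at most $C\mu(r)$. This proves the estimate for $g^+$. The argument for $g^-$ is symmetric.

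Finally, let $x\in\Gamma\cap Z$ with $\nabla u(x)=0$. By the estimates above, each $\psi_i$ has a limit $k_i$ at $x$ within $\{u\ne0\}$. Every blow-up $u_0$ at $x$ therefore satisfies $\partial_iu_0=k_i\partial_nu_0$ and $\partial_nu_0\ge0$. So $u_0$ is a nonzero, monotone, $\beta$-homogeneous function of one variable. The equation in $\{u_0\ne0\}$ determines its coefficients, and $u_0$ is flat. ∎

## 6. Proof of Theorem 2

We need the planar classification from [LP], and include a short proof.

**Lemma 6.1.** Every nonzero $\beta$-homogeneous minimizer in $\mathbb R^2$ is flat.

**Proof.** By (P4) we may assume that $u=r^\beta\varphi(\vartheta)$ changes sign. By (P1), $\varphi\in C^1$.

On each nodal arc, $\varphi''+\beta^2\varphi=f(\varphi)$. Thus $E=\varphi'^2+\beta^2\varphi^2-2W(\varphi)$ is constant on the arc. It equals $\varphi'^2\ge0$ at the endpoints. Writing $|\varphi|=c_\pm w^\beta$, we get
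$$w'^2+w^2=1+\frac{E}{\beta^2c_\pm^2w^{a}},\qquad w(w''+w)=(\beta-1)(1-w^2-w'^2).$$
If $E=0$ on every arc, then each $w$ is a sine arc of length $\pi$, and $u=h(x\cdot\nu)$.

Suppose $E>0$ on some arc. Then $w$ is strictly concave, and $w'^2>(\max w)^2-w^2$ except at its maximum. So the arc is shorter than $\pi$. Multiplying the equation by $\varphi$ gives $\int\varphi'^2<\beta^2\int\varphi^2$. So the arc is longer than $\pi/\beta>\pi/2$.

The adjacent arcs have the opposite sign and the same $E$. The circle is therefore divided into an even number of arcs with lengths in $(\pi/2,\pi)$. This is impossible. ∎

**Proof of Theorem 2.** Take $\alpha\le\beta-1$. Near a regular point, the stated regularity follows from Theorem 1, or from (P1) and the implicit function theorem.

Singular points persist under limits. To see this, let minimizers $u_k$ converge locally uniformly to $u$, and let $x_k\in\Sigma(u_k)$ converge to an interior point $x$. By (P2) and (P3), $x\in\Gamma(u)$ and $\nabla u(x)=0$. If $u$ had a flat blow-up at $x$, Theorem 1 would apply to a rotation of $(u_k)_{x,r}$ for some fixed $r$ and all large $k$. Then $x_k$ would be regular. Hence $x\in\Sigma(u)$. In particular, $\Sigma$ is relatively closed.

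The other hypotheses of Federer's dimension reduction are standard. Blow-ups at singular points are homogeneous minimizers by (P3). A blow-up of a homogeneous minimizer at a singular point $x_0\ne0$ is invariant in the direction $x_0$. A minimizer in $\mathbb R^n$ that is invariant in one direction restricts to a minimizer in $\mathbb R^{n-1}$.

By Lemma 6.1, no singular homogeneous minimizer depends on at most two variables. Federer's argument, as in [W], now gives the assertions about $\Sigma$. ∎

## 7. Proof of Theorem 3

It suffices to take $n=2$, since trivial extensions of minimizers are minimizers. As in [SUW1, SUW2], we use odd reflection. Because $J$ is not convex, we must prove that the reflected function is a minimizer.

*Step 1: a monotone minimizer.* Let $R=(0,L)\times(0,1)$ and $\phi=\varepsilon x_1x_2$. Minimizers in $R$ with boundary values $\phi$ form a set that is compact in $L^1$ and closed under taking maxima. Let $u$ be the largest one. Since $\phi$ is harmonic and nonnegative, truncation gives $0\le u\le\phi$.

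For $0<s<L$, let $u^s=u(\cdot+se_1)$ on $R_s=(0,L-s)\times(0,1)$. Then $u\le u^s$ on $\partial R_s$. On $R_s$ we have
$$J(\max(u,u^s))+J(\min(u,u^s))=J(u)+J(u^s).$$
So $\max(u,u^s)$ is a minimizer with the boundary values of $u^s$. By maximality of $u$, it equals $u^s$. Thus $u_1\ge0$ in $R$.

*Step 2: the odd extension is a minimizer.* Extend $u$ oddly in $x_2$ to $\tilde R=(0,L)\times(-1,1)$. Let $v$ be any competitor in $\tilde R$ with boundary values $\phi$. Since $W$ is even and $\varepsilon x_1$ is harmonic, $\hat v=\min(|v|,\varepsilon x_1)$ satisfies $J(\hat v)\le J(v)$.

The function $q=\varepsilon x_1-\hat v\ge0$ vanishes on $x_2=\pm1$. Let $q^*$ be its Steiner symmetrization in $x_2$, and put $v^*=\varepsilon x_1-q^*$. The lateral traces of $q$ are already symmetric and decreasing in $|x_2|$. They are therefore unchanged, and so is $\int\partial_1q$. The Pólya–Szegő inequality and equimeasurability on vertical lines give $J(v^*)\le J(\hat v)$.

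On almost every vertical line $v$ has a zero, so $v^*(x_1,0)=0$. Thus $v^*$ is even in $x_2$ and equals $\phi$ on $\partial R$. Consequently
$$J(v;\tilde R)\ge2J(v^*;R)\ge2J(u;R)=J(u;\tilde R).$$

*Step 3: a branch point.* The function $u_2(x_1,0)$ is continuous, nonnegative and nondecreasing. Take $L>2$. Since $|u|\le2\varepsilon$ in $B_1((1,0))$, (P2) lets us fix $\varepsilon$, independently of $L$, so that $u=0$ near $(1,0)$.

Comparison with $\phi$ gives $\int_R|\nabla(u-\phi)|^2\le CL^{1+\gamma}$. Hence $\|u-\phi\|_{L^2(\tilde R)}=o(L)$ as $L\to\infty$. By (P1) and interpolation, $u_2(L/2,0)/L\to\varepsilon/2$. Fix $L$ so that $u_2(L/2,0)>0$.

After a horizontal translation, we therefore have
$$\nabla u(x_1,0)=0\ \text{ for }x_1\le0,\qquad u_2(x_1,0)>0\ \text{ for }x_1>0 .$$
The origin is a branch point. By (P2), Lemma 6.1 and the sign of $u$, we have $u_{0,r}\to h(x_2)$ as $r\to0$.

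So the origin is regular, $u$ is $\delta$-monotone near it, and $g^+$ is $C^1$. Since $g^+=0$ for $x_1\ge0$, we have $(g^+)'(0)=0$.

The function $\psi=u_1/u_2$ is nonnegative in $\Omega^+$ near $0$. It is not identically zero there, because $u_2(\cdot,0)$ is not constant near $0$. By Harnack's inequality it is positive. Put $m(r)=\psi(rp^+)$.

*Step 4: $m$ decays more slowly than any power.* In $\Omega^+$ we have $\operatorname{div}(u_2^2\nabla\psi)=0$. By interior estimates, as $r\to0$ the functions $\psi(r\,\cdot)/m(r)$ subconverge locally in $\{x_2>0\}$. Any limit $\psi_0$ satisfies
$$\operatorname{div}(x_2^a\nabla\psi_0)=0,\qquad\psi_0>0,\qquad\psi_0(p^+)=1 .$$

Since $a\ge1$, $\log(1/x_2)$ is a supersolution of this equation. The function $P=\frac18-x_1^2+x_2^2$ is a subsolution. Consider the rectangle $(-\frac12,\frac12)\times(0,\frac14)$. On its vertical sides $P<0$. On its top, $\psi_0\ge cP$ by Harnack's inequality. The maximum principle gives
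$$\psi_0+b\log(1/x_2)\ge cP$$
in the rectangle for every $b>0$. Letting $b\to0$, we obtain a constant $c_0>0$, independent of $s$, such that
$$\liminf_{r\to0}\frac{m(sr)}{m(r)}\ge c_0\qquad\text{for every }s\in(0,\tfrac12).$$
Given $\tau>0$, choose $s$ with $s^\tau<c_0$ and iterate. This yields
$$m(r)\ge c_\tau r^\tau\qquad\text{for all small }r.\tag{7.1}$$

*Step 5: transfer to the free boundary.* For small $r$, let $x_r=(-r,g^+(-r))$ and $v=u_{x_r,r}$. We claim that the conclusion of Proposition 4.3(b) holds for $v$ with $e=e_1$. In that proof, the separation of the phases was used only to cut off the negative phase. We replace that cutoff as follows.

Let $s$ denote the signed height above the image of the axis $\{x_2=0\}$ under the rescaling. Then $v\ge0$ for $s>0$ and $v\le0$ for $s<0$. Along the part of this axis with first coordinate in $(-1,1)$, both $v$ and $\nabla v$ vanish. By (P1), the function $z$ in that proof satisfies $z\le C|s|^{\beta-1}$ in $S$.

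Multiply $\eta$ by $\chi_j(s)$, where $\chi_j=0$ for $s\le j^{-2}$, $\chi_j=1$ for $s\ge j^{-1}$, and $\chi_j$ is affine in $\log s$ in between. The right side of Lemma 3.1(a) is then at most
$$\frac{C}{(\log j)^2}\int_{j^{-2}}^{j^{-1}}s^{a-2}\,ds .$$
This tends to zero because $a\ge1$. Hence $z=0$ in $S\cap\{v>0\}$, which proves the claim.

The claim and the interior Harnack inequality give
$$\psi\ge c\,\psi(x_r+rp^+)\ge c\,m(r)\quad\text{in }\Omega^+\cap B_{\delta r}(x_r).$$
The level curves of $u$ have slope $-\psi$ and converge to the graph of $g^+$. By (7.1),
$$|(g^+)'(-r)-(g^+)'(0)|\ge c\,m(r)\ge c_\tau' r^\tau$$
for every $\tau>0$ and all small $r$. So $(g^+)'$ is not Hölder continuous at $0$ with any exponent. ∎
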